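\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\Mol}{\mathscr M^{\mathrm{rat}}}
\newcommand{\fsim}{\sim_{\mathrm{fin}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\diam}{diam}

\title[Rational maps in the main molecule]{Rational maps in the main molecule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Luo and Park proved that a post-critically finite polynomial lies in the main molecule exactly when its core entropy vanishes. We prove a counterpart for rational maps. A hyperbolic rational map with connected Julia set has conformal dimension one if and only if some iterate can be joined to $z^D$ by a path of geometrically finite maps whose Julia sets are connected and move continuously. For a large class of maps, including all polynomials, the path crosses only finitely many hyperbolic components. Thus, up to iteration, positive core entropy ceases to be an obstruction once one may bifurcate through rational maps.
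\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which maps can be reached from $z^d$ by successive bifurcations? For polynomials the answer is known. Luo and Park \cite{LP} showed that a post-critically finite polynomial can be reached if and only if its core entropy is zero. Gao and Zeng \cite{GZ} have since described the geometrically finite maps in every molecule of polynomials. Both works depend on external rays and Hubbard trees.

A general rational map has neither, but there is a notion of zero entropy. Following Dudko, Hlushchanka and Schleicher \cite{DHS}, a post-critically finite rational map is \emph{crochet} if its post-critical set lies in a connected invariant graph of topological entropy zero. Crochet maps are one of the two building blocks of post-critically finite maps with non-empty Fatou set. Park \cite{Pa1} proved that the hyperbolic ones are those whose Julia sets have Ahlfors-regular conformal dimension one.

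This paper locates the crochet maps in parameter space. Up to iteration, they are precisely the maps that can be reached from a power map (\S\ref{ss:char}). Often finitely many bifurcations suffice (\S\ref{ss:finite}). The resulting picture is quite different from the polynomial one (\S\ref{ss:vs}).

\subsection{Characterizations of crochet maps}\label{ss:char}
Let $\Rat_d$ be the space of rational maps of degree $d\ge2$. A map $f$ is \emph{geometrically finite} if every critical point in its Julia set $J_f$ is preperiodic. A path $(f_t)$ in $\Rat_d$ is \emph{strong} if each $f_t$ is geometrically finite with connected Julia set, and $t\mapsto J_{f_t}$ is continuous in the Hausdorff metric. The name comes from strong convergence of Kleinian groups. We define the \emph{rational main molecule} by
$$\Mol_d:=\{f\in\Rat_d: f\text{ is joined to }z^d\text{ by a strong path}\}.$$
A hyperbolic component with connected Julia sets contains a post-critically finite map, unique up to conjugacy \cite{Mc,Mi}. We call the maps in the component crochet if that map is crochet.

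An \emph{aperiodic continuum} of $f$ is a non-degenerate continuum in $J_f$ whose forward orbit has no periodic point in its closure.

\begin{theorem}\label{thm:A}
Let $f\in\Rat_d$ be hyperbolic with connected Julia set. The following are equivalent.
\begin{enumerate}
\item $J_f$ has Ahlfors-regular conformal dimension one.
\item $f$ is crochet.
\item $f$ has no aperiodic continuum.
\item $f^n\in\Mol_{d^n}$ for some $n\ge1$.
\end{enumerate}
\end{theorem}

\begin{rmk}\leavevmode
\begin{itemize}
\item The equivalence of (1) and (2) is Park's theorem \cite[Theorem A]{Pa1}. We prove the equivalence of (2), (3) and (4).
\item The path constructed for (4) has only countably many non-hyperbolic parameters. Two of them are parabolic and the others are post-critically finite. This mirrors the dynamical plane, where crochet maps are those whose post-critical points are joined by paths meeting the Julia set in a countable set \cite[Theorem B]{DHS}.
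\item The molecules of \cite{LP,GZ} are closures of unions of chains of adjacent components. Our definition uses paths instead. Within polynomials it detects the same obstruction (Proposition \ref{prop:poly}).
\end{itemize}
\end{rmk}

\subsection{Finite chains of hyperbolic components}\label{ss:finite}
A crochet map is \emph{finitely chained} if its invariant graph can be chosen to meet the Julia set in a finite set. Hyperbolic polynomials with connected Julia set are finitely chained, since every bounded Fatou component touches the basin of infinity at a preperiodic point. So are critically fixed rational maps \cite{Hl}, and hyperbolic Newton maps whose critical orbits all converge to roots \cite{DMRS}.

\begin{theorem}\label{thm:B}
Let $f\in\Rat_d$ be hyperbolic and finitely chained. Then some iterate $f^n$ is joined to $z^{d^n}$ by a strong path with only finitely many non-hyperbolic parameters.
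\end{theorem}

\subsection{Main molecules of rational maps vs polynomials}\label{ss:vs}
By \cite{LP}, no iterate of a polynomial with positive core entropy, such as the airplane, belongs to the polynomial main molecule. In the space of rational maps the opposite holds.

\begin{cor}
Let $f$ be any hyperbolic polynomial of degree $d$ with connected Julia set. For some $n$, there are hyperbolic components $\mathcal H_0,\dots,\mathcal H_k$ of $\Rat_{d^n}$, all with connected Julia sets, such that
$$z^{d^n}\in\mathcal H_0,\qquad f^n\in\mathcal H_k,\qquad \partial\mathcal H_{i-1}\cap\partial\mathcal H_i\neq\emptyset\quad(1\le i\le k).$$
\end{cor}

The obstruction that survives is conformal dimension. For instance, no iterate of a hyperbolic map with Sierpi\'nski carpet Julia set lies in the rational main molecule.

\subsection{Techniques and strategies in the proofs}
For (4)$\Rightarrow$(3), we show that a compact invariant set without periodic points survives along every strong path. The equivalence of (2) and (3) is derived from the decomposition theory of \cite{DHS}. Both arguments are in \S\ref{sec:aper}.

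The main work is (2)$\Rightarrow$(4). In \S\ref{sec:flip} we introduce a surgery, the \emph{flip}, which slides one critical value along a zero entropy graph without changing the map on the graph. We show that every flip is realized by a strong path.

A high iterate has many critical points far from the graph. In \S\ref{sec:edge} we use them to create a new edge with prescribed dynamics. By adding new edges and discarding old ones, we reach a polynomial whose finite critical values lie on a tree of fixed internal rays (\S\ref{sec:proof}). Parabolic bifurcations occur only at the beginning and the end (\S\ref{sec:para}).

\subsection{Notes and discussions}
Luo \cite{L1,L2} studied geometrically finite degenerations of the main hyperbolic components of polynomials and of rational maps. Gao and Zeng \cite{GZ} relate polynomial molecules to maximal Fatou chains, a notion developed for rational maps in \cite{DHS,CGZ}. They also perturb critical points of polynomials from the Julia set into the Fatou set, which is close in spirit to \S\ref{ss:realize}. Our parabolic bifurcations rest on the theory of Cui and Tan \cite{CT}.

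Several other ideas are borrowed. The flip is a Hurwitz move, related to Timorin's regluing \cite{Ti} and to the captures of Wittner \cite{Wi}, and we use it as a Stallings fold \cite{St}. Lemma \ref{lem:levy} is a version of results of Pilgrim and Tan \cite{PT} and Park \cite{Pa2}. Passing to a high iterate to gain combinatorial room follows \cite{BM,Me}. The proof of Theorem \ref{thm:hol} uses Kato's notion of continuum-wise expansivity \cite{Ka}.

\subsection{Open questions}
Our methods leave three points unsettled.

\begin{question}
Is the iterate in Theorem \ref{thm:A} necessary?
\end{question}

\begin{question}
Does Theorem \ref{thm:B} hold for all hyperbolic crochet maps?
\end{question}

\begin{question}
Can the closure of a crochet component meet the closure of a non-crochet component with connected Julia sets? No strong path could pass from one to the other.
\end{question}

\subsection*{Conventions}
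The post-critical set of $F$ is $P_F$. For a hyperbolic post-critically finite map, a \emph{center} is the center of a Fatou component and a \emph{ray} is a closed internal ray.

We write $f\sim g$ if an iterate of $f$ is joined to an iterate of $g$ by a strong path with countably many non-hyperbolic parameters. We write $f\fsim g$ if there are only finitely many. Both are equivalence relations, because an iterate of a strong path is a strong path. Conjugate hyperbolic maps with connected Julia sets are equivalent.

\section{Crochet maps and aperiodic continua}\label{sec:aper}

This section proves the following two results.

\begin{theorem}\label{thm:aper}
A hyperbolic post-critically finite map is crochet if and only if it has no aperiodic continuum.
\end{theorem}

\begin{theorem}\label{thm:hol}
Let $(f_t)_{t\in[0,1]}$ be a strong path, and let $\Lambda\subset J_{f_0}$ be a compact forward invariant set without periodic points. Then there is a continuous family of embeddings $\phi_t:\Lambda\to J_{f_t}$ with $\phi_0=\mathrm{id}$ and $\phi_t\circ f_0=f_t\circ\phi_t$.
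\end{theorem}

A map and its iterates have the same aperiodic continua. So we obtain:

\begin{cor}\label{cor:inv}
If $f\sim g$ are hyperbolic and $f$ is crochet, then $g$ is crochet.
\end{cor}

\subsection{Zero entropy graphs}\label{ss:graphs}
Let $F$ be a hyperbolic post-critically finite crochet map, with invariant graph $G$. As in \cite[\S4]{DHS}, the graph is finite, its vertices are preperiodic, and it meets the Fatou set along rays.

The directed graph of the Markov map $F|_G$ has no intersecting cycles (compare \cite[\S2]{LP}). After passing to an iterate, we can therefore order the edges $\gamma_1,\gamma_2,\dots$ so that
\begin{equation}\label{eq:order}
F(\gamma_i)\subset\gamma_1\cup\dots\cup\gamma_i,
\end{equation}
and $F(\gamma_i)$ covers $\gamma_i$ at most once. Every orbit in $G$ is eventually trapped in an interval on which $F$ is monotone. Hence:
\begin{itemize}
\item[(N)] $G$ contains finitely many periodic points, and each orbit in $G$ lands on one of them or converges to a critical cycle.
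\end{itemize}
In particular $G\cap J_F$ is a countable set of preperiodic points.

A \emph{face} is a component of $\hC\setminus G$. It is a disk. A \emph{corner} at a point of $G$ is a sector between two consecutive germs of $G$ at that point.

Fix a finite forward invariant set $P\subset G$ of centers with $P_F\subset P$. Fix a tree $S\subset G$ that contains $P$ and has its endpoints in $P$. Let $\Delta$ be a union of small closed equipotential disks about the points of $P$, with $F(\Delta)\subset\Delta$.

An \emph{$n$-sheet} is a component of $\hC\setminus F^{-n}(S)$. It is mapped homeomorphically onto $\hC\setminus S$ by $F^n$. Its \emph{core} is the closure of its part outside $F^{-n}(\Delta)$. The rest of the sheet consists of \emph{spikes}, which are radial sectors of the disks forming $F^{-n}(\Delta)$. The outer arc of each spike lies in the core.

\begin{lem}\label{lem:sheets}\leavevmode
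\begin{enumerate}
\item The diameters of the cores of $n$-sheets tend to $0$ uniformly.
\item If the core of a sheet misses $G$, then the closure of the sheet meets $G$ only at centers.
\item Let $\alpha$ be an arc in a face, joining two centers in $G$. For large $n$, the cores meeting $\alpha$ stay at a definite distance from $G$. The boundaries of their sheets contain a walk with the same initial and terminal corners as $\alpha$. This walk meets $G$ only at centers, and leaves each of them through the corner by which it arrived.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The disk $\hC\setminus(S\cup\Delta)$ has locally connected boundary. So it is a finite union of connected sets, each lying in a small round disk away from $P_F$. Inverse branches of $F^n$ contract these disks uniformly.

(2) If $G$ contains a point of a closed spike other than its center, then $G$ contains the whole ray through that point. This ray meets the core.

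(3) The sets $F^{-n}(\Delta)$ increase and eventually contain both ends of $\alpha$ in their interiors. So the cores meet $\alpha$ within a fixed compact subset of the face. By (1) they stay away from $G$. By (2) the boundary of each corresponding sheet is a closed walk that meets $G$ only at centers and never changes corner.

Now follow $\alpha$. When it passes from one core to another, the two sheets have a common boundary point outside $G$. When it crosses a disk of $F^{-n}(\Delta)$, it stays in one sector of that disk minus $G$. Then the sheets at its entry and exit points reach the center of the disk in the same corner. The same applies at the two ends of $\alpha$, so the boundary walks can be joined as claimed.
\end{proof}

\subsection{Construction of aperiodic continua}
We use the following consequence of \cite[Theorems A--D and \S6]{DHS}; see also \cite[\S1]{Pa1}.

\begin{theorem}[Dudko--Hlushchanka--Schleicher]\label{thm:DHS}
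If a hyperbolic post-critically finite map is not crochet, then some iterate $F$ satisfies one of the following.
\begin{itemize}
\item[(a)] Some essential simple closed curve $\gamma\subset\hC\setminus P_F$ has two distinct preimage components $\gamma_0,\gamma_1$ isotopic to $\gamma$ rel $P_F$.
\item[(b)] A monotone quotient map $\pi$ of $\hC$ semi-conjugates $F$ to a map $g$ that has an invariant topological sphere $X$ on which it is an expanding Thurston map.
\end{itemize}
\end{theorem}

For $q\ge2$, let $\Omega_q$ be the subshift generated by coding an irrational rotation with $q$ equal intervals, and let $\sigma$ be the shift. Every power of the rotation is minimal. So:
\begin{itemize}
\item[($*$)] for $s\in\Omega_q$ and $p\ge1$, every letter occurs infinitely often in $(s_{kp})_{k\ge0}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:aper}]
Suppose $F$ is crochet. An aperiodic continuum contains no preperiodic point, so it misses $F^{-n}(G)$. It then lies in the core of an $n$-sheet for every $n$, contrary to Lemma \ref{lem:sheets}(1). For the converse we treat the two cases of Theorem \ref{thm:DHS}.

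\smallskip
\emph{Case (a).} Fix homotopies from $\gamma$ to $\gamma_0$ and $\gamma_1$ in $\hC\setminus P_F$. Lifting them repeatedly gives distinct components $\gamma_w$ of $F^{-n}(\gamma)$, indexed by $w\in\{0,1\}^n$, all homotopic to $\gamma$.

The map $F$ uniformly expands the hyperbolic metric of $\hC\setminus P_F$ on the relevant compact set. So for $s\in\{0,1\}^{\mathbb N}$ the curves $\gamma_{s|n}$ converge to a closed curve $C_s\subset J_F$. It is homotopically non-trivial, hence non-degenerate. It depends continuously on $s$, and $F(C_s)=C_{\sigma s}$.

If $z\in C_s$, then $z$ is joined to $\gamma_{s|n}$ by a path whose image under $F^n$ has length at most a constant $L$. The number of homotopy classes of paths of length at most $L$ from a point of $J_F$ to $\gamma$ is bounded. Each class determines the component of $F^{-n}(\gamma)$ reached by its lift at $z$. Hence $z$ lies on $C_s$ for only finitely many $s$.

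The set $\bigcup_{s\in\Omega_2}C_s$ is compact and invariant. A point of period $p$ in $C_s$ would lie in $C_{\sigma^{kp}s}$ for all $k$, and these sequences are distinct by ($*$). So each $C_s$ with $s\in\Omega_2$ is an aperiodic continuum.

\smallskip
\emph{Case (b).} The preimage under $\pi$ of an aperiodic continuum of $g|_X$ is a continuum whose orbit closure has no periodic point. Such a continuum lies in $J_F$. So it suffices to work in $X$.

Cover $X$ by small open disks $D_1,\dots,D_q$ whose closures contain at most one post-critical point each. Let $\Theta_j\subset X\setminus\overline{D_j}$ be a polygonal arc through all the remaining post-critical points.

Each component of $X\setminus g^{-k}(\Theta_j)$ is a disk on which $g^k$ has at most one critical point. Any two of its points are therefore joined by a bounded number of lifts of small paths. So the largest diameter $m_k$ of these components decays exponentially in a visual metric \cite[Chapter 8]{BM}. Fix $\varepsilon$ much smaller than all $\diam\Theta_j$ and $\operatorname{dist}(\Theta_j,D_j)$. Replacing $g$ by an iterate, we may assume $\sum_{k\ge1}m_k<\varepsilon$.

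Take $s\in\Omega_q$ and set $C_0=\Theta_{s_0}$. Consider the components of $X\setminus g^{-k}(\Theta_{s_k})$ whose closures meet $C_{k-1}$, and let $C_k$ be the union of their boundaries. These boundaries are connected, and distinct closures meet only along them. So $C_k$ is a continuum.

We have $g^j(C_j)\subset\Theta_{s_j}$. For $j<k$, the Hausdorff distance between $g^j(C_k)$ and $g^j(C_{k-1})$ is at most $m_{k-j}$. Hence $C_k$ converges to a non-degenerate continuum contained in
$$\{z:\text{ there is }s\in\Omega_q\text{ with }g^k(z)\notin D_{s_k}\text{ for all }k\ge0\}.$$
This set is compact and forward invariant. A point of period $p$ lies in some $D_j$, and $s_{kp}=j$ for some $k$ by ($*$). So the set has no periodic point.
\end{proof}

\subsection{Persistence along strong paths}
Let $h$ be geometrically finite and let $\overline P$ be the closure of its post-critical set. Then $\overline P\cap J_h$ is a finite set of preperiodic points. We need two consequences.

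First, a compact invariant subset of $J_h$ without periodic points avoids $\overline P$. By the Schwarz lemma it is a hyperbolic set, so it is stable under perturbation.

Second, there is $\rho>0$ such that every non-degenerate continuum $C\subset J_h$ has an iterate of diameter greater than $2\rho$. Indeed, for $\rho$ small, each non-preperiodic orbit in $J_h$ is infinitely often at distance at least $4\rho$ from $\overline P$. The continuum $C$ contains a non-preperiodic point. If all its iterates had diameter at most $2\rho$, the shrinking lemma would give $\diam C=0$.

\begin{proof}[Proof of Theorem \ref{thm:hol}]
By stability, it suffices to show that a family $\phi_t$ defined on $[0,a)$ extends to $t=a$. Put $h=f_a$ and let $\rho$ be as above; it may be taken arbitrarily small.

By compactness there are $N$ and $\delta$ with the following property. Every continuum of diameter at least $\rho$ in the $\delta$-neighborhood of $J_h$ has an image under some $h^k$, $k\le N$, of diameter greater than $2\rho$. Choose $b<a$ so that, for $t\in[b,a)$, the set $J_{f_t}$ lies in this neighborhood and $f_t^k$ is $\rho/4$-close to $h^k$ for all $k\le N$.

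We claim that each trajectory $\{\phi_t(z):b\le t<a\}$ has diameter at most $\rho$. If not, let $c$ be the first time at which some trajectory $C=\{\phi_t(z):b\le t\le c\}$ has diameter $\rho$. Choose $k\le N$ with $\diam h^k(C)>2\rho$. Since $\phi_t(f_0^k(z))=f_t^k(\phi_t(z))$, the trajectory of $f_0^k(z)$ over $[b,c]$ has diameter greater than $3\rho/2$. This contradicts the choice of $c$.

Hence $\phi_t$ converges uniformly to a continuous map $\phi_a:\Lambda\to J_h$ with $\phi_a\circ f_0=h\circ\phi_a$. Suppose that $x\in\phi_a(\Lambda)$ has period $p$. Then $Z=\phi_a^{-1}(x)$ is compact and $f_0^p$-invariant. For $t$ near $a$, the set $\phi_t(Z)$ lies in a neighborhood of $x$ on which $f_t^p$ is injective. So $f_0^p|_Z$ is injective and positively expansive, which forces $Z$ to be finite \cite{CK}. This gives a periodic point in $\Lambda$, a contradiction.

Thus $\phi_a(\Lambda)$ is hyperbolic. Let $\psi_t$ be its continuation for $t$ near $a$. The $f_t$-orbits of $\psi_t(\phi_a(z))$ and $\phi_t(z)$ both shadow the $h$-orbit of $\phi_a(z)$, so $\psi_t\circ\phi_a=\phi_t$. In particular $\phi_a$ is injective.
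\end{proof}

The next statement is not used later. It shows that the paths of Theorem \ref{thm:B} must in general leave the space of polynomials.

\begin{prop}\label{prop:poly}
If a strong path of polynomials joins $z^d$ to a post-critically finite polynomial $f$, then $f$ has core entropy zero.
\end{prop}

\begin{proof}
Otherwise the Hubbard tree contains a horseshoe \cite[Lemma 6.4]{LP}. So there are angles $\theta\ne\theta'$ whose external rays land together and whose joint orbit closure $K$ contains no periodic angle.

Normalize the path to be monic. Its Julia sets are locally connected \cite{TY}, and only periodic rays land at periodic points. So at each parameter the rays with angles in $K$ land on a compact invariant set without periodic points. This set is hyperbolic, and the landing pattern of these rays is stable. The pattern is then constant along the path, which is impossible at $z^d$.
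\end{proof}

\section{Bifurcation from flips}\label{sec:flip}

Here we define flips and prove that they are realized by strong paths (Theorem \ref{thm:flip}).

\subsection{Networks and flips}

\begin{defn}[Networks]
A \emph{network} is a pair $(F,G)$, where $F$ is a post-critically finite branched covering of $S^2$ with a periodic critical point, and $G\supset P_F$ is a finite connected graph with preperiodic vertices. We require that
\begin{itemize}
\item $F(G)\subset G$ and (N) holds,
\item all periodic points in $G$ are fixed, and
\item the fixed critical points are attracting for $F|_G$.
\end{itemize}
The network is \emph{geometric} if $F$ is rational and $G$ meets the Fatou set along rays. It is \emph{hyperbolic} if it is geometric and $F$ is hyperbolic.

Networks $(F,G)$ and $(F',G')$ are \emph{isomorphic} if $\psi\circ F=F'\circ\psi'$ for orientation preserving homeomorphisms $\psi,\psi'$ that agree on $G$ and send it to $G'$.
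\end{defn}

Faces are disks, so isomorphic networks are Thurston equivalent. We identify isomorphic networks, and say that a network is hyperbolic if it is isomorphic to a hyperbolic one.

Let $(F,G)$ be hyperbolic. Let $\rho:[0,1]\to G$ be an arc between two centers with no critical value in its interior. Two distinct lifts $\rho',\rho''$ of $\rho$ with a common initial point $w$ form an \emph{admissible pair} if
\begin{itemize}
\item[(A1)] their interiors are disjoint from $G$,
\item[(A2)] their terminal points are distinct, and at most one lies in $G$, and
\item[(A3)] when $w\in G$, they leave $w$ in the same corner.
\end{itemize}
For $t\in(0,1]$, slit the sphere along the arc $\rho'[0,t]\cup\rho''[0,t]$. On each of the two banks, glue $\rho'(s)$ to $\rho''(s)$ for all $s\le t$. The result is a sphere. The point $w$ splits in two, while $\rho'(t)$ and $\rho''(t)$ merge into one point $c_t$.

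By (A1)--(A3), the graph $G$ embeds in the new sphere. Identify the two spheres by a homeomorphism that is the identity on $G$ and outside a thin neighborhood of the slit. Then $F$ induces a branched covering $F_t$ with $F_t|_G=F|_G$, and $c_t$ is a critical point with value $\rho(t)$. Put $F_0=F$. We call $(F_1,G)$ the \emph{flip} of $(F,G)$ along $\rho',\rho''$.

\begin{theorem}\label{thm:flip}
The flip $(F_1,G)$ is a hyperbolic network, and $F_1\sim F$. If $\rho$ meets $J_F$ in a finite set, then $F_1\fsim F$.
\end{theorem}

\subsection{Realizing networks}
For a network $(F,G)$, let $Q$ be a forward invariant vertex set containing $P_F$ and all periodic points in $G$, such that $F$ is injective on edges. We use Thurston's theorem with marked points \cite{DH,BCT}: the marked map $(F,Q)$ is equivalent to a marked rational map if and only if it has no Thurston obstruction, and the rational map is unique up to conjugacy. The Latt\`es exception does not arise, since $F$ has a periodic critical point.

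\begin{lem}\label{lem:levy}
If $(F,Q)$ is obstructed, then it has a Levy cycle $(\gamma_j)$. Put its curves in minimal position with $G$, and let $\tilde\gamma_j$ be the degree one lift of $\gamma_j$ isotopic to $\gamma_{j-1}$. Then $\tilde\gamma_j$ is in minimal position with $G$, and $\tilde\gamma_j\cap F^{-1}(G)\subset G$.
\end{lem}

\begin{proof}
Take an irreducible obstruction. Let $M$ be the integer matrix counting the lifts of each of its curves isotopic to each other one.

By (N), the Markov map $F|_G$ has no intersecting cycles. So $\#(F^{-n}(\gamma)\cap G)$ grows polynomially for each curve $\gamma$ in minimal position. Every essential curve meets $G$, so the entries of $M^n$ grow polynomially. An irreducible non-negative integer matrix with this property is a cyclic permutation. As the Thurston eigenvalue is at least one, all the lifts involved have degree one.

Let $i_j=\#(\gamma_j\cap G)$. Then
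$$i_j=\#(\tilde\gamma_j\cap F^{-1}(G))\ge\#(\tilde\gamma_j\cap G)\ge i_{j-1}.$$
Going around the cycle gives equality throughout.
\end{proof}

A corner at a fixed critical point is \emph{tight} if every iterate of $F$ maps it homeomorphically onto a corner. A geometric network has no tight corners, because angles are multiplied by the local degree.

\begin{lem}\label{lem:straight}
If $(F,Q)$ is unobstructed and $G$ has no tight corner, then $(F,G)$ is isomorphic to a geometric network.
\end{lem}

\begin{proof}
Let $a$ be a fixed critical point of local degree $k$. Repeated pullback assigns to the germs of $G$ at $a$ weakly cyclically ordered angles, on which $F$ acts as multiplication by $k$. Suppose some corner had angle zero. Then a maximal block of such corners, with periodic angle, would be mapped into itself by an iterate. Each corner covers at least one corner, so the corners of this block would be tight.

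Thus the angles are distinct. After precomposing $F$ with a homeomorphism fixing $G$ pointwise, there is a local coordinate at $a$ in which $F(z)=z^k$ and $G$ is a union of radii.

Let $h$ be the rational map equivalent to $(F,Q)$. Choose an equivalence $h\circ\psi_1=\psi_0\circ F$ that matches these coordinates with B\"ottcher coordinates on a neighborhood $N$ of the fixed critical points, with $\psi_0,\psi_1$ isotopic rel $Q\cup N$. Lift to homeomorphisms with $h\circ\psi_{n+1}=\psi_n\circ F$. By the usual pullback argument they converge uniformly to a map $\iota$ with $h\circ\iota=\iota\circ F$.

By (N), each point $y\in F^{-1}(G)$ eventually enters $Q\cup N$. So the sequence $\psi_n(y)$ is eventually constant. It follows that $\iota$ is injective on $F^{-1}(G)$. As a uniform limit of orientation preserving homeomorphisms, it preserves the cyclic order at each vertex.

Extend $\iota|_G$ over the faces to a homeomorphism $\psi$, and lift it to a homeomorphism $\psi'$ extending $\iota|_{F^{-1}(G)}$. These give an isomorphism with $(h,\iota(G))$, which is geometric by construction.
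\end{proof}

\subsection{Realizing flips}\label{ss:realize}

\begin{proof}[Proof of Theorem \ref{thm:flip}]
Let $E=\rho^{-1}(J_F)$, a countable compact subset of $(0,1)$. Each component of $[0,1]\setminus E$ contains exactly one $s$ for which $\rho(s)$ is a center.

\smallskip
\emph{Step 1: if $\rho(t)$ is preperiodic, then $(F_t,G)$ is isomorphic to a geometric network.}

The surgery changes only corners containing a germ of $\rho'$ or $\rho''$. Afterwards such a corner still contains a germ of $F_t^{-1}(G)$ not in $G$. So no tight corner appears. For the same reason a fixed critical point stays critical: at a non-critical fixed point, $G$ and its preimage have the same germs. Thus $(F_t,G)$ is a network.

Let $Q$ contain $\rho(t)$ and the points where the slit meets $G$. If $(F_t,Q)$ were obstructed, the lifts $\tilde\gamma_j$ of Lemma \ref{lem:levy} would avoid the reglued slit. They would then be lifts under $F$ as well, and the rational map $F$ would have a Levy cycle. So Lemma \ref{lem:straight} applies.

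\smallskip
\emph{Step 2: a path near each $t_0\in E$.}

Let $(h,G)$ be the geometric network given by Step 1 at $t_0$, and let $D=\deg h$. The only critical point of $h$ in $J_h$ is the simple critical point $c=c_{t_0}$, and $c\notin G$.

Take a $(2D-2)$-dimensional slice of $\Rat_D$ through $h$, transverse to the conjugacy class. Keeping the multiplicities and orbit relations of the other critical points imposes at most $2D-3$ analytic conditions. So there is a non-constant holomorphic family $h_\lambda$ in the slice, with $h_0=h$, that satisfies them. Let $v(\lambda)$ be the remaining critical value.

For small $\lambda$ there is a holomorphic motion $\iota_\lambda$ of $G$ with $h_\lambda\circ\iota_\lambda=\iota_\lambda\circ h$. Indeed, $G\cap J_h$ is a hyperbolic set because it contains no critical point. Outside a small neighborhood of this set, define the motion by pulling back B\"ottcher coordinates along $G$. Inside, extend it by the contracting inverse branches, as in the proof of stability of hyperbolic sets. Extend $\iota_\lambda$ to the sphere by the $\lambda$-lemma.

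Consider the equation
$$v(\lambda)=\iota_\lambda(\rho(t)).$$
At $t=t_0$ the solution $\lambda=0$ is isolated. Otherwise all $h_\lambda$ would be Thurston equivalent to $h$, contrary to rigidity. By Weierstrass preparation there is a continuous solution $\lambda(t)$ for $t$ near $t_0$, with $\lambda(t_0)=0$. Put $g_t=h_{\lambda(t)}$.

The two continuous families of coverings $\iota_{\lambda(t)}^{-1}\circ g_t\circ\iota_{\lambda(t)}$ and $F_t$ are isomorphic at $t_0$. They have the same critical values and agree on $G$. By homotopy lifting they differ by a continuous family of homeomorphisms of the domain. These fix $G$ pointwise, because the moving critical point stays off $G$. So $g_t$ realizes $F_t$ together with the graph $G$. In particular, $g_t$ is post-critically finite for $t\in E$ and hyperbolic otherwise.

\smallskip
\emph{Step 3: identifying the hyperbolic components.}

Let $t\notin E$ be near $t_0$, and let $\rho(s)$ be the center of the ray containing $\rho(t)$. Thicken the radial segment $[\rho(s),\rho(t)]$, its forward images and $P_F$ to a union $\Delta$ of disjoint closed disks in the Fatou set of $g_t$. We may arrange that each disk contains one center and $g_t(\Delta)\subset\operatorname{int}\Delta$.

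The coverings $F_t$ and $F_s$ differ by a regluing over $\Delta$. So, as for $F_s$, every component of $g_t^{-1}(\Delta)$ is a disk containing at most one component of $\Delta$. By induction the same holds for all $g_t^{-n}(\Delta)$. Hence all Fatou components are disks and $J_{g_t}$ is connected.

The post-critically finite map in the hyperbolic component of $g_t$ is obtained by surgery in these disks \cite{Mc}, so it is equivalent to $F_s$. Thus $g_t$ lies in the hyperbolic component of the rational map realizing $F_s$.

\smallskip
Finally, cover $E$ by finitely many disjoint closed intervals with endpoints outside $E$, each inside an interval from Step 2. By Step 3 the corresponding paths can be joined to each other, and to $F_0$ and $F_1$, inside hyperbolic components. Julia sets vary continuously at hyperbolic and at post-critically finite maps, so the resulting path is strong. Its non-hyperbolic parameters correspond to $E$.
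\end{proof}

\section{Adding an edge to a network}\label{sec:edge}

Let $(F,G)$ be a hyperbolic network, and let $P\subset G$ be a finite forward invariant set of centers containing $P_F$. The \emph{label} $\ell(a)$ of a center $a$ is the fixed center on which its orbit lands.

An \emph{antenna} at a fixed center $q$ is an arc in $G$ from $q$ to a non-periodic point of $P$, its \emph{tip}. It is required to consist of two rays and to have no branch point of $G$ in its interior.

\begin{theorem}\label{thm:edge}
Suppose every fixed center has an antenna. Let $\alpha$ be an arc in a face, joining centers $a,b\in G$ with $\ell(a)\ne\ell(b)$. Let $\beta$ be any arc in $G\cup\alpha$ from $\ell(a)$ to $\ell(b)$. Then there is a hyperbolic network $(F',G\cup\alpha)$ with $F'\sim F$ such that
\begin{itemize}
\item $F'$ agrees with an iterate of $F$ on $G$, and $P_{F'}\subset P$;
\item $F'$ maps $\alpha$ homeomorphically onto $\beta$.
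\end{itemize}
If $G\cap J_F$ is finite, then $F'\fsim F$. If in addition $\beta\subset G$ or $\beta=\alpha$, then $G\cup\alpha$ meets $J_{F'}$ in a finite set.
\end{theorem}

The statements on finiteness will follow from Theorem \ref{thm:flip} and the construction.

\subsection{The case $\beta\subset G$}\label{ss:case1}
Choose the tree $S$ of \S\ref{ss:graphs} to contain $\beta$. In each component of $S\setminus P$, choose one end and join it to each other end by an arc in that component. Make the choices so that $\beta$ is a concatenation of these arcs. Pushed slightly apart, the arcs form a tree $T$ with vertex set $P$.

A flip depends only on the isotopy class rel $P$ of the arc used. So we may flip along lifts of an edge of $T$ and read off the effect on the planar graph $F^{-n}(T)$: the common initial vertex splits, and the terminal vertices merge. We will flip $F^n$ only along lifts of edges of $T$ and of antennas. Hence the critical values stay in $P$.

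A \emph{tile} is a component of $\hC\setminus F^{-n}(G)$. It is \emph{free} if its boundary contains no arc of $G$. A \emph{piece} is a lift under $F^n$ of a component of $S\setminus P$, or of the interior of an antenna. It is \emph{free} if all the tiles touching it are free. A free piece is disjoint from $G$, so lifts in free pieces satisfy (A1).

A flip only changes how sides of tiles outside $G$ are glued. So a flip in two free pieces replaces them by two free pieces, and does not affect the freeness of any other piece or tile.

\subsection*{Step 1: finding a path}
Take $n$ large and consider the walk from Lemma \ref{lem:sheets}(3). Sheets that share an edge have intersecting cores. So the sheets within any bounded number of such steps from the walk still have cores far from $G$, and their tiles are free. In particular, the pieces used by the walk are free.

Replace each passage through a piece by lifts of edges of $T$, and erase loops. This gives a path $\Xi$ in $F^{-n}(T)$, with the same end corners as $\alpha$, whose edges lie in free pieces. It never changes corner at a point of $G$. It is \emph{simple}, in the sense that it visits each vertex outside $G$, and each corner of $G$, at most once.

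\subsection*{Step 2: detaching the path from $G$}
Suppose $\Xi$ visits a center $w\in G$ other than at its two ends, with edges $e,e'$. The Fatou component of $w$ meets a core far from $G$, so its diameter is bounded below. There are finitely many such components. As $n$ is large, $F^n(w)$ is a fixed center.

Turn around $w$ from $e$ away from $e'$, and from $e'$ away from $e$. Let $s,s'$ be the first lifts of the antenna at $F^n(w)$ that we meet. They occur within one full turn of the image, hence within a bounded number of sheets. So they are free and lie in the same corner as $e,e'$.

The terminal points of $s,s'$ have preperiod greater than $n$. Their Fatou components are therefore small, and they meet cores far from $G$. So these terminal points are not in $G$.

They are also distinct. Otherwise $s\cup s'$ would be a Jordan curve separating $e,e'$ from $G\setminus\{w\}$. Both halves of $\Xi$ would have to leave through the common terminal point, contradicting simplicity.

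Thus $s,s'$ are admissible. After the flip, $e$ and $e'$ meet at the copy of $w$ that is not in $G$. If the two merged vertices both lay on $\Xi$, erase the resulting loop. The path is again simple and has fewer visits to $G$. The antenna lifts at the remaining visits are still free and still end outside $G$. So we can repeat until the interior of $\Xi$ is disjoint from $G$.

\subsection*{Step 3: folding}
Suppose the image of $\Xi$ in $T$ backtracks. Then two consecutive edges of $\Xi$ are lifts of the same edge of $T$, starting at a vertex outside $G$. Their other ends are distinct because $\Xi$ is simple. They have the same image, so they are not $a$ and $b$, and at most one of them lies in $G$.

The pair is therefore admissible. The flip merges the two ends, and deleting the two edges leaves a shorter path with the same properties.

Eventually the image of $\Xi$ is the geodesic in $T$ from $\ell(a)$ to $\ell(b)$, which is $\beta$. So the current map has a lift of $\beta$ whose interior is disjoint from $G$ and which joins the end corners of $\alpha$. The face is a disk, so this lift is isotopic to $\alpha$ rel $G$. We take it as $\alpha$.

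This proves the theorem when $\beta\subset G$, with one extra property:
\begin{equation}\label{eq:free}
\text{every tile with a side on }\alpha\text{ is free.}
\end{equation}

\subsection{The case $\alpha\subset\beta$}
Let $\alpha^0$ be a parallel copy of $\alpha$. Use \S\ref{ss:case1} to add $\alpha^0$, mapped onto any arc of $G$ from $\ell(a)$ to $\ell(b)$. Use it again for the graph $G\cup\alpha^0$, to add $\alpha$ with image $(\beta\setminus\alpha)\cup\alpha^0$. Call the resulting rational map $h$.

Let $\chi$ be a homeomorphism isotopic to the identity rel $G$ with $\chi(\alpha^0)=\alpha$, and put $F'=\chi\circ h$. Then $F'(\alpha)=\beta$. Let $I\subset\alpha$ be the subarc mapped onto $\alpha$. Choose $\chi$ so that $F'|_I$ has exactly one periodic point $x$ in the interior of $\alpha$, which is repelling. Then $(F',G\cup\alpha)$ is a network. By \eqref{eq:free}, no tile of this network has sides on both $\alpha$ and $G$.

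We check the hypotheses of Lemma \ref{lem:straight}. A corner between $\alpha$ and $G$ is subdivided by the preimage graph, so it is not tight. A tight corner would thus be a tight corner of $(h,G)$, and there are none.

Let $Q$ be a vertex set of $(h,G)$ containing $a,b$. Enlarge it to a vertex set $Q'$ of $G\cup\alpha$ by adding $x$. Suppose $(F',Q')$ has a Levy cycle as in Lemma \ref{lem:levy}. If it missed $\alpha$, it would be a Levy cycle of the rational map $(h,Q)$. So some $k_j=\#(\gamma_j\cap\alpha)$ is positive.

The points of $\tilde\gamma_j$ that map to $\alpha$ lie in $G\cup\alpha$, hence in $I$. By minimal position,
$$k_j=\#(\tilde\gamma_j\cap I)\le\#(\tilde\gamma_j\cap\alpha)=k_{j-1}.$$
Equality holds around the cycle, so $\tilde\gamma_j$ crosses $\alpha$ only in $I$.

After crossing $I$, the curve $\tilde\gamma_j$ enters a tile with no side on $G$. It can leave only through $G\cup\alpha$, so it crosses $I$ again. Hence $\tilde\gamma_j$ never meets $G$. It lies in a face of $G$ whose only marked point is $x$, so it is inessential. This is a contradiction.

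By Lemma \ref{lem:straight}, the network $(F',G\cup\alpha)$ is hyperbolic. Its rational map is Thurston equivalent to $h$, hence conjugate to $h$. This completes the proof of Theorem \ref{thm:edge}. \qed

\section{Two parabolic bifurcations}\label{sec:para}

Flips do not change the number of attracting fixed points. The following two statements do.

\begin{prop}\label{prop:split}
Let $f$ be a hyperbolic post-critically finite map. There is a hyperbolic post-critically finite map $F\fsim f$ with the following properties.
\begin{enumerate}
\item The periodic Fatou components of $F$ are fixed. They fall into groups of four, each group sharing a fixed boundary point, with different points for different groups.
\item There is a fixed center $u$ such that $\ell(p)\ne u$ for all $p\in P_F\setminus\{u\}$.
\item If $f$ is finitely chained, so is $F$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:merge}
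Let $f$ be a hyperbolic post-critically finite polynomial of degree $D$. Suppose its finite critical values are fixed and lie on a non-degenerate tree $T_0\subset\mathbb C$ made of fixed rays. Then $f\fsim z^D$.
\end{prop}

\subsection{Pinching and plumbing}
We use the following special case of \cite[Theorems 1.3--1.5 and \S9]{CT}; see also \cite[\S2.3]{GYZ}.

\begin{theorem}[Cui--Tan]\label{thm:CT}\leavevmode
\begin{enumerate}
\item Let $f_0$ be hyperbolic. Let $\Sigma$ be a finite forest, disjoint from the critical orbits, whose edges are invariant arcs joining non-critical attracting fixed points, within their immediate basins, to the Julia set. Then there is a path of quasiconformal conjugates $\phi_t\circ f_0\circ\phi_t^{-1}$ converging to a geometrically finite map $h$. The maps $\phi_t$ converge uniformly to a semi-conjugacy $\phi$ with $\phi(J_{f_0})=J_h$. The non-trivial fibers of $\phi$ are the components of the sets $f_0^{-n}(\Sigma)$.
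\item Every geometrically finite map with a parabolic cycle is the limit of such a path, starting at a subhyperbolic map, for which $\phi$ is a homeomorphism between the Julia sets.
\end{enumerate}
\end{theorem}

When the Julia sets are connected, both paths are strong, by the uniform convergence of $\phi_t$. In (2), the map $\phi$ also matches the Fatou components and their degrees.

We apply (1) to the following model. Let $f$ be hyperbolic and post-critically finite, with $f(P_f)$ consisting of fixed points. Within its hyperbolic component one may prescribe the Blaschke products on the critical and post-critical Fatou components \cite{Mc,Mi}. On a fixed component $U$ of degree $k$ we use
$$z\longmapsto z\,\frac{2z^{k-1}+1}{2+z^{k-1}}.$$
The $k-1$ radii on which $z^{k-1}\ge0$ are invariant. They replace the $k-1$ fixed rays of $f$ in $U$. The critical points lie on the segments $\{z^{k-1}\in(-\frac12,0)\}$. Each segment is mapped into itself, so it misses all preimages of the radii.

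Mark a point $m_U$ on one of these segments. On the non-periodic components use power maps branched only over the marked point of the image, and mark its unique preimage. Call the resulting hyperbolic map $f_0$. Its critical orbits avoid the invariant radii, so any forest of such radii can be pinched.

\subsection{Proofs}

\begin{proof}[Proof of Proposition \ref{prop:split}]
In each periodic Fatou component choose four periodic rays, so that all the landing points are distinct. Replace $f$ by an iterate for which these rays and the points of $f(P_f)$ are fixed. If $f$ is finitely chained, arrange also that each ray of its graph maps to a fixed ray.

Let $\Sigma$ be the union of the corresponding radii of $f_0$. It is a disjoint union of stars with four legs. Pinch $\Sigma$ to obtain $h$. Then $h$ has no critical point in its Julia set, so Theorem \ref{thm:CT}(2) leads to a hyperbolic map. Let $F$ be the post-critically finite map in its component.

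The Fatou components of $F$ correspond to the \emph{regions} into which the iterated preimages of $\Sigma$ cut the Fatou set of $f_0$. The periodic regions are the four sectors at each attracting fixed point. They are fixed, and they touch at the collapsed star. This proves (1).

A non-periodic post-critical region contains a marked point, so it maps to a sector containing some $m_U$. For (2), let $u$ correspond to any other sector.

For (3), let $W$ be a Fatou component of $f_0$. A compact subset of $W$ meets only finitely many preimages of stars. So any two regions in $W$ are joined by a finite chain of regions touching at collapsed stars. A lift of an invariant radius either lies in one region or is collapsed. In both cases its landing point is on the boundary of a region of $W$ after pinching.

Hence a finite chain of Fatou components of $f$ containing $P_f$ yields a finite chain for $F$ containing $P_F$, with preperiodic contact points. The rays to these points, with their forward images, form the required graph.
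\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:merge}]
Form $f_0$ without changing the basin of infinity, and pinch the tree of radii corresponding to $T_0$. The limit is a polynomial $h$ with a parabolic fixed point of multiplier $1$, which we place at $0$. The finite critical values of $f_0$ lie on the invariant segments. So those of $h$ lie in the immediate parabolic basins of $0$.

Write $h(z)=z+az^{\nu+1}+\cdots$, and put $h_\lambda=\lambda h$ for real $\lambda<1$ near $1$. In the coordinate $w=-1/(\nu az^\nu)$, the map $h_\lambda$ is
$$w\longmapsto\lambda^{-\nu}(w+1+o(1)).$$
So for large $R$, independent of $\lambda$, the petals $\{\operatorname{Re}w>R\}$ lie in the immediate basin $U_\lambda$ of the attracting fixed point $0$.

Each compact subset of the parabolic basin enters these petals in bounded time. Two things follow. First, compact subsets of the Fatou set of $h$ lie in the Fatou set of $h_\lambda$ for $\lambda$ near $1$, so $J_{h_\lambda}\to J_h$. Second, the finite critical values of $h$ can be joined to the petals by arcs in the basins, so those of $h_\lambda$ lie in $U_\lambda$.

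As $U_\lambda$ is simply connected and contains all finite critical values, its preimage is connected. Thus $U_\lambda$ is completely invariant, and $h_\lambda$ lies in the hyperbolic component of $z^D$.
\end{proof}

\section{Crochet maps have an iterate in the main molecule}\label{sec:proof}

We now prove the remaining implication.

\begin{theorem}\label{thm:main}
Let $f$ be a hyperbolic crochet map of degree $d$. Then $f\sim z^d$. If $f$ is finitely chained, then $f\fsim z^d$.
\end{theorem}

We refer to the second situation as the \emph{finite case}. In that case every graph below meets the Julia set in a finite set, so every step preserves $\fsim$. Throughout, $F$ denotes the current map and is replaced by an iterate when convenient. Labels never change, since each step replaces the map on the current graph by an iterate.

\subsection{Stars and antennas}
Let $F$ and $u$ be given by Proposition \ref{prop:split}. By Corollary \ref{cor:inv}, $F$ is crochet. Let $G$ be its graph. Add rays joining the four fixed centers of each group to their common boundary point, and iterate so that these rays are fixed. They form disjoint \emph{stars}.

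Let $q$ be a fixed center. Let $q',q''\ne u$ be two other centers of its star, and consider the tripod joining $q,q',q''$. Since $q$ is critical, the tripod has a second lift at $q$. Its other two ends cannot be $q'$ and $q''$, because two tripods in the sphere that meet exactly in their three ends have opposite cyclic orders. So one of these ends is not periodic.

This gives an arc made of two rays, from $q$ to a non-periodic center, which maps onto the arc of the star from $q$ to a center $q^*\notin\{q,u\}$. Its lifts at $q$ under high iterates accumulate on every ray at $q$. Since $G\cap J_F$ is countable, we can choose one such lift for each $q$, so that they are pairwise disjoint and meet $G$ only at their initial points. Add them to $G$ as antennas. After iteration, the antenna at $q$ maps onto the star arc $[q,q^*]$.

Let $B$ be the union of the stars and antennas. It is an invariant forest. Let $P$ consist of $P_F$ and the tips. Then
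\begin{equation}\label{eq:label}
\ell(p)\ne u\qquad\text{for all }p\in P\setminus\{u\}.
\end{equation}

\begin{lem}\label{lem:equal}
For networks containing $B$, Theorem \ref{thm:edge} also holds when $a\ne b$ and $\ell(a)=\ell(b)=q$, with the conclusion on $\beta$ replaced by $F'(\alpha)=[q,q^*]$.
\end{lem}

\begin{proof}
Choose a ray at $a$, in the initial corner of $\alpha$, that lands outside the graph. A nearby lift of the antenna at $q$ under a high iterate meets the graph only at $a$. Add it. Its tip has label $q^*$. Join this tip to $b$ by Theorem \ref{thm:edge}, with $\beta=[q^*,q]$, and iterate once more.
\end{proof}

\subsection{Reduction to a tree}
Subdivide $G$ so that the vertex set is forward invariant, contains $P$, and every edge has two distinct ends, at least one of them a center. Let $V$ be the set of vertices that are centers. By \eqref{eq:order}, the edges $\gamma_1,\dots,\gamma_r$ outside $B$ can be ordered so that each
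$$G_i=B\cup V\cup\gamma_1\cup\dots\cup\gamma_i$$
is invariant. Call $j$ \emph{joining} if the ends of $\gamma_j$ lie in two different components of $G_{j-1}$.

\begin{lem}
For each $i=r,r-1,\dots,0$ there is a hyperbolic network, with map equivalent to $F$ and critical values in $P$, whose graph is
$$H_i=G_i\cup\bigcup_{j>i,\ j\text{ joining}}\varepsilon_j .$$
Here $\varepsilon_j$ is an arc between two points of $V$, one in each of the components of $G_{j-1}$ joined by $\gamma_j$. Its interior is disjoint from the rest of $H_i$. On $G_i$ the map agrees with an iterate of $F$.
\end{lem}

\begin{proof}
We have $H_r=G$. Given $H_i$, we add a new arc $\varepsilon'_j$ for each joining $j\ge i$, in increasing order of $j$.

For $j>i$, let $\varepsilon'_j$ be a parallel copy of $\varepsilon_j$. Suppose $i$ is joining. If both ends of $\gamma_i$ are in $V$, let $\varepsilon'_i$ be parallel to $\gamma_i$. Otherwise $\gamma_i$ joins a point of $V$ to a Julia vertex $x\in G_{i-1}$. The next edge of $H_i$ around $x$ belongs to $G_{i-1}$ and ends in $V$. Let $\varepsilon'_i$ follow these two edges in the face between them.

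Put $L_j=G_{i-1}\cup\bigcup_{i\le k\le j}\varepsilon'_k$. By induction on $j$, two points of $V$ are connected in $L_j$ if and only if they are connected in $G_j$. The ends $a,b$ of $\varepsilon'_j$ are connected in the invariant graph $G_j$, hence so are $\ell(a)$ and $\ell(b)$.

If $\ell(a)\ne\ell(b)$, add $\varepsilon'_j$ by Theorem \ref{thm:edge} with $\beta\subset L_j$. Otherwise use Lemma \ref{lem:equal}. In both cases $L_j$ becomes invariant. At the end, $L_r$ is invariant and connected and contains $P$. Discard the rest of the graph and set $H_{i-1}=L_r$.

In the finite case the $\gamma_j$ may be taken to be rays, each mapping to a fixed ray. List the fixed ones first. If $\gamma_j$ is fixed, then so are $a$ and $b$, and we take $\beta=\varepsilon'_j$. If not, $\ell(a)$ and $\ell(b)$ are connected by fixed rays, hence in $G_{j-1}$, and we take $\beta\subset L_{j-1}$. So the graphs keep meeting the Julia set in finite sets.
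\end{proof}

Since $G_0$ is a forest and each $\varepsilon_j$ joins two different components, $H_0$ is a tree.

\subsection{A cone over a tree}
The graph $H_0$ has a single face. For each star, choose a corner at one of its centers other than $u$. List these centers as $p_1,\dots,p_m$, in the cyclic order of the corners along the face.

By Theorem \ref{thm:edge}, add disjoint arcs from $p_j$ to $p_{j+1}$ for $1\le j<m$, each mapped onto itself. Each consists of two fixed rays. Let $T_0$ be the union of these arcs and the stars, without the ray at $u$. It is a tree of fixed rays containing every fixed center except $u$.

Let $z$ be a point of $P\setminus B$, or the tip of the antenna at $u$. Choose a corner of $H_0$ at $z$, and join it to the $p_j$ that precedes it in the cyclic order. All these arcs can be taken disjoint. By \eqref{eq:label}, Theorem \ref{thm:edge} and Lemma \ref{lem:equal} let us add them so that they map into $T_0$.

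Let $Y$ be the union of $T_0$, these arcs, and the antennas at the centers other than $u$. Then $Y$ is a tree containing $P\setminus\{u\}$. It meets $J_F$ in a finite set, and $F(Y)=T_0$. Discard everything except $Y\cup B$.

Every cycle of $Y\cup B$ passes through $u$, so every face has a corner at $u$. This remains true when arcs starting at $u$ are added. So we can add an arc $\rho_p$ from $p$ to $u$ for each $p\in P\setminus\{u\}$. We treat the fixed $p$ first, with $\beta=\rho_p$, and then the others, with $\beta=\rho_{\ell(p)}$.

Put $R=\bigcup_p\rho_p$ and keep only the graph
$$G=Y\cup R.$$
It contains finitely many centers, and each of its faces has a corner at $u$. The only preimage of $u$ in $G$ is $u$. Moreover
\begin{equation}\label{eq:image}
F(G)\subset T_0\cup\bigcup_{p\text{ fixed}}\rho_p .
\end{equation}

\subsection{Reduction to a polynomial}
Define an auxiliary bipartite graph $X$ as follows.
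\begin{itemize}
\item Its white vertices are the preimages of $u$.
\item Its black vertices are the preimages of $P\setminus\{u\}$, where each preimage lying in $G$ is replaced by its corners.
\item Its edges are the lifts of the arcs $\rho_p$ that are not contained in $G$.
\end{itemize}
The interior of $\rho_p$ contains no branch point of $G$. So the interiors of the edges of $X$ are disjoint from $G$.

\begin{lem}
After passing to a high iterate, all white vertices lie in one component of $X$.
\end{lem}

\begin{proof}
There are finitely many corners at centers of $G$, and each lies in a face with a corner at $u$. Lemma \ref{lem:sheets}(3), applied with $S=R$, joins each of them to $u$ in $X$.

The graph $F^{-1}(R)$ is connected, because the tree $R$ contains all critical values. From any white vertex follow a path in $F^{-1}(R)$ until it first meets $G$. It arrives at $u$ or in one of the corners above.
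\end{proof}

Suppose there is more than one white vertex. Then some black vertex is joined to two different white vertices. The two edges are an admissible pair, since $u$ is the only white vertex in $G$.

The flip merges the two white vertices and splits the black vertex in two. Both halves remain joined to the merged vertex. So the white vertices stay in one component, and their number drops by one.

After finitely many flips, $u$ is its own only preimage. Placing $u$ at infinity makes $F$ a polynomial.

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to remove the non-fixed critical values of the polynomial $F$. Let $z$ be one. By construction, an arc $\eta\subset Y$ joins $z$ to a fixed center and is otherwise disjoint from $T_0\cup P$. Take two lifts of $\eta$ at a critical point over $z$.

By \eqref{eq:image}, they can meet $G$ only at their terminal points, and then only in $Y$. As $Y$ contains all finite critical values, $F^{-1}(Y)$ is a tree, and it contains $Y$. So the terminal points are distinct and are not both in $Y$. The pair is admissible.

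The flip keeps $F$ a polynomial, and lowers the total critical multiplicity over non-fixed values by one. After finitely many flips, all finite critical values are fixed centers on $T_0$. Proposition \ref{prop:merge} now joins $F$ to a power map.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
All four conditions in Theorem \ref{thm:A} depend only on the hyperbolic component, so we may assume $f$ is post-critically finite. Then (1)$\Leftrightarrow$(2) is \cite[Theorem A]{Pa1}, and (2)$\Leftrightarrow$(3) is Theorem \ref{thm:aper}.

A power map has no aperiodic continuum, since every arc of the circle contains periodic points. So (4)$\Rightarrow$(3) follows from Theorem \ref{thm:hol}. Finally, Theorem \ref{thm:main} gives (2)$\Rightarrow$(4) and Theorem \ref{thm:B}.
\end{proof}

\begin{thebibliography}{DMRS}

\bibitem[BM]{BM} M. Bonk and D. Meyer, \emph{Expanding Thurston maps}, Math. Surveys Monogr. 225, Amer. Math. Soc., 2017.

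\bibitem[BCT]{BCT} X. Buff, G. Cui and L. Tan, \emph{Teichm\"uller spaces and holomorphic dynamics}, Handbook of Teichm\"uller theory IV, Eur. Math. Soc., 2014.

\bibitem[CK]{CK} E. Coven and M. Keane, \emph{Every compact metric space that supports a positively expansive homeomorphism is finite}, IMS Lecture Notes Monogr. Ser. 48 (2006).

\bibitem[CGZ]{CGZ} G. Cui, Y. Gao and J. Zeng, \emph{Invariant graphs in Julia sets and decompositions of rational maps}, arXiv:2408.12371.

\bibitem[CT]{CT} G. Cui and L. Tan, \emph{Hyperbolic-parabolic deformations of rational maps}, Sci. China Math. 61 (2018); arXiv:1501.01385.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

\bibitem[DMRS]{DMRS} K. Drach, Y. Mikulich, J. R\"uckert and D. Schleicher, \emph{A combinatorial classification of postcritically fixed Newton maps}, Ergodic Theory Dynam. Systems 39 (2019).

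\bibitem[DHS]{DHS} D. Dudko, M. Hlushchanka and D. Schleicher, \emph{A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients}, arXiv:2209.02800.

\bibitem[GYZ]{GYZ} Y. Gao, L. Yang and J. Zeng, \emph{On rational maps with buried critical points}, arXiv:2002.03544.

\bibitem[GZ]{GZ} Y. Gao and J. Zeng, \emph{Polynomials in molecules}, arXiv:2601.18605.

\bibitem[Hl]{Hl} M. Hlushchanka, \emph{Tischler graphs of critically fixed rational maps and their applications}, arXiv:1904.04759.

\bibitem[Ka]{Ka} H. Kato, \emph{Continuum-wise expansive homeomorphisms}, Canad. J. Math. 45 (1993).

\bibitem[L1]{L1} Y. Luo, \emph{On geometrically finite degenerations I: boundaries of main hyperbolic components}, arXiv:2101.07880.

\bibitem[L2]{L2} Y. Luo, \emph{On geometrically finite degenerations II: convergence and divergence}, Trans. Amer. Math. Soc. 375 (2022).

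\bibitem[LP]{LP} Y. Luo and I. Park, \emph{Polynomials with core entropy zero}, arXiv:2205.13704.

\bibitem[Mc]{Mc} C. McMullen, \emph{Automorphisms of rational maps}, Holomorphic functions and moduli I, Springer, 1988.

\bibitem[Me]{Me} D. Meyer, \emph{Invariant Peano curves of expanding Thurston maps}, Acta Math. 210 (2013).

\bibitem[Mi]{Mi} J. Milnor, \emph{Hyperbolic components}, Contemp. Math. 573 (2012).

\bibitem[Pa1]{Pa1} I. Park, \emph{Julia sets with Ahlfors-regular conformal dimension one}, arXiv:2209.13384.

\bibitem[Pa2]{Pa2} I. Park, \emph{Levy and Thurston obstructions of finite subdivision rules}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem[PT]{PT} K. Pilgrim and L. Tan, \emph{Combining rational maps and controlling obstructions}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[St]{St} J. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).

\bibitem[TY]{TY} L. Tan and Y. Yin, \emph{Local connectivity of the Julia set for geometrically finite rational maps}, Sci. China Ser. A 39 (1996).

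\bibitem[Ti]{Ti} V. Timorin, \emph{Topological regluing of rational functions}, Invent. Math. 179 (2010).

\bibitem[Wi]{Wi} B. Wittner, \emph{On the bifurcation loci of rational maps of degree two}, Ph.D. thesis, Cornell University, 1988.

\end{thebibliography}

\end{document}
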